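# Leighton's theorem fails for special cube complexes, and quasi-isometry and commensurability of hyperbolic groups are undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct infinitely many finite special square complexes that have the same universal cover, a Fuchsian building, but pairwise incommensurable fundamental groups. This disproves Haglund's conjecture that Leighton's covering theorem extends to special cube complexes. It also shows that hyperbolic groups with Menger curve boundary need not be quasi-isometrically rigid. The same construction shows that no algorithm decides whether two hyperbolic groups are commensurable. Finally, it gives a single hyperbolic group Γ such that no algorithm decides whether a given hyperbolic group is quasi-isometric to Γ.

## 1. Introduction

Leighton [Le] proved that two finite graphs with a common cover have a common finite cover. Bass and Kulkarni [BK] derived this from the covering theory of graphs of groups, in the following form: any two uniform lattices of a tree are commensurable up to conjugacy. Lim and Thomas [LT] developed the corresponding covering theory for complexes of groups, with a view to lattices in higher-dimensional complexes such as hyperbolic buildings. We address the question of how much of the commensurability theorem survives there.

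### Previous results

The theorem fails for products of two trees, which have both residually finite and non-residually finite uniform lattices (Wise [Wi], Burger–Mozes [BM]). Haglund [Ha, Problem 2.4] proposed that it should hold for the special cube complexes of Haglund and Wise [HW], whose fundamental groups have strong separability properties.

**Haglund's conjecture** (see [Wo2]). *Two finite special cube complexes with isomorphic universal covers have a common finite cover.*

The conjecture has been proved for:

- Bourdon's right-angled Fuchsian buildings (Haglund [Ha]);
- certain Salvetti complexes (Huang [Hu]);
- trees with fins, and complexes with certain Kneser links (Woodhouse [Wo1, Wo2]);
- the right-angled buildings of all graph products of finite groups (Shepherd [Sh]).

The results on buildings give hyperbolic groups with Menger curve boundary that are quasi-isometrically rigid, meaning that every quasi-isometric group is virtually isomorphic to them. Margolis, Shepherd, Stark and Woodhouse [MSSW, §1] record as open whether all hyperbolic groups with Menger curve boundary are rigid in this sense.

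The isomorphism problem for hyperbolic groups is solvable (Sela [Se], Dahmani–Groves [DGr], Dahmani–Guirardel [DGu]). Arzhantseva, Lafont and Minasyan [ALM] constructed a class of finitely presented groups with solvable isomorphism problem and unsolvable commensurability problem. Bridson and Wilton [BW] showed that several properties of hyperbolic groups, including largeness, are undecidable. To my knowledge, the commensurability and quasi-isometry problems for hyperbolic groups have remained open.

### New results

Two groups are *commensurable* if they have isomorphic subgroups of finite index.

Every complex in the following three theorems is a finite, connected, special square complex whose universal cover is a Fuchsian building. Its fundamental group is therefore torsion-free, hyperbolic, two-dimensional and residually finite, with Menger curve boundary.

**Theorem A.** *There are complexes Z₁, Z₂, … with isomorphic universal covers whose fundamental groups are pairwise incommensurable. In particular, no two have a common finite cover.*

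This disproves Haglund's conjecture and answers the question of [MSSW] negatively.

**Theorem B.** *There are a complex Z and a computable sequence of complexes Zᵢ such that*

{i : π₁Zᵢ is quasi-isometric to π₁Z}

*is not recursively enumerable.*

**Theorem C.** *There is a computable sequence of pairs of complexes (Zᵢ, Zᵢ′) such that Zᵢ and Zᵢ′ have isomorphic universal covers for every i, and*

{i : π₁Zᵢ and π₁Zᵢ′ are commensurable}

*is not recursive. This is also the set of i for which Zᵢ and Zᵢ′ have a common finite cover.*

### Method

Over a fixed Coxeter group we place a graph with a double cover. We arrange that the monodromy of the double cover vanishes over the whole group but over none of its finite quotients. We then encode these data in the gluing maps of a building, in such a way that every isomorphism has to respect them. Xie's rigidity theorem turns the resulting statements about complexes into statements about groups.

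Section 3 states the encoding as Theorem 3.2. Section 4 deduces Theorems A–C from it, and Sections 5 and 6 prove it.

**Remark.** We do not use the Conjugacy Theorem of [LT], which fails as stated in dimension two. In the notation of that paper, let H = (ℤ/m ∗ ℤ/m) × (ℤ/m′ ∗ ℤ/m′) act on a product of two regular trees with quotient a square. Then G_H has finite index in the full automorphism group. For suitable m, m′ it therefore contains a torsion-free simple lattice [BM]. This lattice acts freely but cannot embed in the residually finite group H.

## 2. Building complexes

Fix a hyperbolic quadrilateral R with sides 1, 2, 3, 4 in cyclic order. Its angle between sides 1 and 2 is π/3, and its other angles are π/2.

A *building complex* is a finite connected complex obtained by gluing copies of R along equally numbered sides by the identity, subject to the following conditions for some q ≥ 2 and N ≥ 3.

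- Edges of types 1 and 2 lie in q+1 faces. Edges of types 3 and 4 lie in N faces.
- The link at each vertex of type {1,2} is the incidence graph of a projective plane of order q.
- All other links are complete bipartite graphs.

Every link has girth at least 4. So if we regard the faces as squares, a building complex is a nonpositively curved square complex. Isomorphisms and coverings of complexes are cellular, but need not preserve types.

We use three known facts.

**(F1)** The universal cover of a building complex is a thick Fuchsian building, by the local characterization of buildings [Ti, GP]. It is CAT(−1), and its boundary is the Menger curve ([Be]; see also [MSSW, §1]).

**(F2)** (Xie [X1, X2], extending Bourdon–Pajot [BP].) A quasi-isometry between two Fuchsian buildings that admit cocompact lattices is at bounded distance from an isomorphism. If one group acts properly and cocompactly on two Fuchsian buildings, they are equivariantly isomorphic.

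**(F3)** (Agol [Ag].) A finite nonpositively curved cube complex with hyperbolic fundamental group has a special finite cover.

By (F2), two building complexes have quasi-isometric fundamental groups if and only if their universal covers are isomorphic. They have commensurable fundamental groups if and only if they have a common finite cover.

By (F3), a special finite cover of a building complex can be found by enumerating its finite covers. Passing to finite covers changes neither of the two relations above. It therefore suffices to prove Theorems A–C for building complexes.

## 3. A Coxeter group and its decorated sets

### 3.1. The group

Fix n ≥ 2 and a prime p ≥ 2n+2. For 0 ≤ s ≤ n, define two sets in the affine plane 𝔽ₚ²:

- A_s is the set of points with first coordinate 2s or 2s+1;
- B_s is the set of lines with slope 2s or 2s+1.

Let L be the incidence graph on A ∪ B, where A = ⋃A_s and B = ⋃B_s.

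For all s and t, the subgraph spanned by A_s ∪ B_t is connected. To see this, start at (2s,y), follow slope 2t+1 to first coordinate 2s+1, and return along slope 2t. This leads to (2s,y+1). So all points (2s,y) lie in one component, and every vertex of the subgraph is within distance two of such a point.

Let W be the right-angled Coxeter group of L. It is generated by the vertices of L, which are involutions, and adjacent vertices commute. Put

U = ⟨e₀, …, eₙ | e₀², …, eₙ²⟩.

Let F < U be the subgroup of words of even length. It has index two and is free of rank n. Define a surjection

φ: W → U × U, with φ(a) = (e_s,1) for a ∈ A_s and φ(b) = (1,e_t) for b ∈ B_t.

**Lemma 3.1.** *The subgroup H = φ⁻¹{(f,f) : f ∈ F} is finitely generated.*

The proof is a Morse argument in the style of Bestvina–Brady [BB] and Brady [Br].

*Proof.* Let T be the Cayley tree of U. Define the *height* of w ∈ W to be the distance in T between the two coordinates of φ(w). Along each edge {w,wv} of the Cayley graph of W, the height changes by ±1.

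Left multiplication by H preserves height. The H-orbits in W correspond to the F-orbits of ordered pairs of vertices of T, so only finitely many have height at most 1. It is therefore enough to show that the vertices of height at most 1 span a connected subgraph.

Let w have height k ≥ 2. The generators that lower its height are those that move one coordinate of φ(w) toward the other. They form a set A_s ∪ B_t. Any two of them are joined by a path v₀, …, v_j in A_s ∪ B_t. Since consecutive generators on this path commute,

wv₀, wv₀v₁, wv₁, wv₁v₂, …, wv_j

is a path in the Cayley graph. Its vertices have heights k−1 and k−2.

Thus, in a path whose endpoints have height at most 1, any vertex of maximal height k ≥ 2 can be bypassed through lower vertices. Repeating this gives a path of height at most 1. ∎

### 3.2. Decorated sets

A transitive right W-set Ω is *admissible* if ω, ωa, ωb, ωab are distinct for every ω ∈ Ω and every edge ab of L. In particular, no generator fixes a point of Ω.

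Call Ω *regular* if Ω = W/W′, where W′ is normal in W and contained in [W,W]. Regular sets are admissible, since the abelianization of W is the finite group (ℤ/2)^{A∪B}. Left multiplication gives a transitive group of automorphisms of a regular set.

A *decorated set* (Ω,Y) consists of:

- an admissible set Ω;
- a graph Y whose edges are labelled by vertices of L;
- a map from the vertices of Y to Ω, such that each edge labelled v joins a vertex over some ω to a vertex over ωv.

It has *size at most β* if the fibre over each ω has at most β vertices and meets at most β edges.

A W-map f: Ω′ → Ω, with Ω′ transitive, gives a *pullback* (Ω′,f\*Y). Its fibre over ω′ is a copy of the fibre of Y over f(ω′). Its v-edges over {ω′,ω′v} are copies of the v-edges over {f(ω′),f(ω′)v}. Pullback preserves size.

Two decorated sets (Ω₁,Y₁) and (Ω₂,Y₂) have a *common cover* if there are a transitive W-set Ω′ and W-maps fᵢ: Ω′ → Ωᵢ such that f₁\*Y₁ and f₂\*Y₂ are isomorphic as labelled graphs over Ω′. The common cover is *finite* if Ω′ is finite.

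By pulling back further, we may always assume that Ω′ = W for a common cover, and that Ω′ is finite and regular for a common finite cover.

**Theorem 3.2 (Realization).** *Fix W and β ≥ 2. To each finite decorated set 𝐘 of size at most β one can assign a building complex Z(𝐘), computable from β and 𝐘, with the following properties.*

1. *𝐘₁ and 𝐘₂ have a common cover if and only if Z(𝐘₁) and Z(𝐘₂) have isomorphic universal covers.*
2. *𝐘₁ and 𝐘₂ have a common finite cover if and only if Z(𝐘₁) and Z(𝐘₂) have a common finite cover.*

By (F2), these conditions are equivalent to quasi-isometry and commensurability of the fundamental groups, respectively.

## 4. Proofs of Theorems A–C

### 4.1. Double covers associated with a presentation

Take a finite presentation on n generators, with one distinguished relator ρ. Identify the free group on its generators with F. For each relator r, choose w_r ∈ W with φ(w_r) = (r,1). The elements w_r, together with H, generate the preimage of Mihailova's fibre product [Mi] in F × F.

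Let Θ be a wedge of oriented, edge-labelled cycles, called *petals*, with base vertex y₀. There is one petal spelling each element of a finite generating set of H, and one spelling each w_r. Let ε be the first edge of the petal for ρ.

For a regular set Ω, let Θ × Ω be the graph with vertices (y,ω), in which each v-edge from y to y′ gives an edge from (y,ω) to (y′,ωv). It is a covering of Θ. Left multiplication permutes its components transitively.

Let Σ ⊂ Ω. *Mark* the lifts of ε that begin at the vertices (y₀,ω) with ω ∈ Σ. Form a double cover of Θ × Ω by taking two sheets and interchanging them along the marked edges. This is a decorated set, which we denote by **Y**(Ω,Σ).

Its size is bounded in terms of Θ alone. Its pullback along a W-map f: Ω′ → Ω of regular sets is **Y**(Ω′,f⁻¹Σ).

Call a component of Θ × Ω *twisted* if its preimage in the double cover is connected. Equivalently, it contains a closed path that crosses marked edges an odd number of times. If no component is twisted, then **Y**(Ω,Σ) and **Y**(Ω,∅) are isomorphic over Ω.

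To test for twisting it suffices to consider *petal paths*, that is, concatenations of lifted petals and their inverses.

A *product* is a formal product ξ of factors u r^{±1} u⁻¹, where r is a relator and the *conjugator* u lies in F. Write |ξ| ∈ F for its value.

**Lemma 4.1.**

1. *Consider a petal path in Θ × W from (y₀,w) to (y₀,w′). Write φ(w) = (u,v) and φ(w′) = (u′,v′), and suppose u ∈ F. The path determines a product ξ with u′v′⁻¹ = |ξ|uv⁻¹. There is one factor for each crossing of a relator petal. Its conjugator is the first coordinate of φ at the origin of that oriented lifted petal.*
2. *Let ξ be any product, and suppose that φ(w′) = (u′,v′) ∈ F × F satisfies u′v′⁻¹ = |ξ|. Then ξ is the product of some petal path from (y₀,1) to (y₀,w′).*

*Proof.* A petal for H replaces (u,v) by (uf,vf) with f ∈ F, so it preserves uv⁻¹. The petal for r runs from (u,v) to (ur,v), so it multiplies uv⁻¹ on the left by uru⁻¹. This proves (1).

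For (2), the petals for H let us make the first coordinate any element of F without changing uv⁻¹. We can therefore realize the factors of ξ one at a time, from right to left. We end at some w″ with φ(w″) = (u″,v″) ∈ F × F and u″v″⁻¹ = u′v′⁻¹. Then w″⁻¹w′ ∈ H, so further petals for H lead to w′. ∎

### 4.2. A central involution

Let E be the quotient of F in which ρ is made central, ρ² = 1, and all the other relators are killed. Let z ∈ E be the image of ρ. If a product ξ has k factors involving ρ, then |ξ| maps to zᵏ in E.

**Lemma 4.2.** *Mark all lifts of ε, that is, take Σ = Ω.*

1. *If z ≠ 1, then no component of Θ × W is twisted.*
2. *If z survives in a finite quotient of E, then for some finite regular Ω no component of Θ × Ω is twisted.*
3. *If z dies in every finite quotient of E, then for every finite regular Ω all components of Θ × Ω are twisted.*

*Proof.* By symmetry, it suffices to examine closed petal paths at (y₀,1).

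(1) Such a path has a product of value 1. So zᵏ = 1, and k is even.

(2) Let F₀ be the kernel of the map from F to the given finite quotient. Choose a finite-index normal subgroup W′ of W inside [W,W] ∩ φ⁻¹(F₀ × F₀). A closed path over W/W′ lifts to a path in Θ × W that ends over an element of W′. Its product has value in F₀, so k is even.

(3) Write Ω = W/W′. The subgroup

F₁ = {f ∈ F : (f,1) ∈ φ(W′)}

is normal and of finite index in F. Let F₂ be the kernel of F → E. Then F/F₁F₂ is a finite quotient of E, so ρ ∈ F₁F₂. Choose f ∈ F₁ ∩ ρF₂.

By the definition of E, every element of F₂ is the value of a product with an even number of ρ-factors. So f is the value of a product with an odd number of them. Choose w′ ∈ W′ with φ(w′) = (f,1). Lemma 4.1(2) gives a path from (y₀,1) to (y₀,w′) that crosses marked edges an odd number of times. Its image in Θ × Ω is closed. ∎

Call Σ ⊂ Ω *saturated* if {y₀} × Σ is the intersection of {y₀} × Ω with a union of components of Θ × Ω. For finite Ω, the *density* of Σ is |Σ|/|Ω|.

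**Proposition 4.3.** *Suppose z ≠ 1. Consider the decorated sets **Y**(Ω,Σ) with Ω finite and regular and Σ saturated.*

1. *Any two of them have a common cover.*
2. *If z survives in a finite quotient of E, then **Y**(Ω,∅) and **Y**(Ω,Ω) have a common finite cover.*
3. *If z dies in every finite quotient of E, then two of them with different densities have no common finite cover.*

*Proof.* After any pullback, each component has either all or none of its lifts of ε marked. By Lemma 4.2(1), every pullback to W is therefore isomorphic to **Y**(W,∅). This proves (1).

For (2), pull back to a finite regular set that maps both to Ω and to the set provided by Lemma 4.2(2).

For (3), let Σ have density θ, and let f: Ω′ → Ω be any W-map with Ω′ finite and regular. Let c be the number of components of Θ × Ω′. Each component contains the same number of vertices (y₀,ω′), and f⁻¹Σ has density θ. So exactly θc components carry marks, and these are twisted by Lemma 4.2(3).

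The pullback thus has (2−θ)c components. Since c depends only on Ω′, isomorphic pullbacks over Ω′ have equal densities. ∎

We now supply suitable presentations. Write [g,t] = g⁻¹t⁻¹gt. Given a finite presentation of a group G and a word g, add a new generator t and the distinguished relator ρ = [g,t]. Then

E = ⟨G × ⟨z | z²⟩, t | t⁻¹gt = gz, t⁻¹zt = z⟩.

**Lemma 4.4.**

1. *If g has infinite order in G, then z ≠ 1.*
2. *If g has even order in some finite quotient of G, then z survives in a finite quotient of E.*
3. *If g dies in every finite quotient of G, then z dies in every finite quotient of E.*

*Proof.* If g has infinite or even order, then g ↦ gz, z ↦ z defines an automorphism of ⟨g⟩ × ⟨z⟩. In case (1), E is therefore an HNN extension of G × ℤ/2.

In case (2), E maps onto the corresponding HNN extension of a finite group, and z survives there. That group is finitely generated and virtually free, hence residually finite.

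Part (3) follows from z = [g,t]. ∎

### 4.3. Proof of Theorem A

Higman's group

G₀ = ⟨aᵢ (i ∈ ℤ/4) | aᵢ⁻¹aᵢ₊₁aᵢ = aᵢ₊₁²⟩

has no nontrivial finite quotient, and its generators have infinite order [Hi1]. Take G = G₀ and g = a₀. By Lemma 4.4, z is nontrivial but dies in every finite quotient of E.

By Proposition 4.3 and Theorem 3.2, it remains to find saturated sets with infinitely many different densities.

The exponent sum of t defines a surjection τ: F → ℤ that kills every relator. Given k ≥ 1, choose a finite regular set Ω = W/W′ with

φ(W′) ⊂ τ⁻¹(kℤ) × τ⁻¹(kℤ).

For w with φ(w) = (u,v) ∈ F × F, the residue of τ(uv⁻¹) modulo k depends only on the image of w in Ω. It takes all k values, and it is constant along petal paths by Lemma 4.1(1). So Θ × Ω has at least k components.

A single component thus gives a saturated set of density in (0,1/k]. As k is arbitrary, infinitely many densities occur. ∎

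### 4.4. Proof of Theorem C

We use Slobodskoi's theorem [Sl], in the form of [BW, Theorem 2.1]: *there is a finitely presented group Q for which the set of words that survive in some finite quotient is not recursive.*

For a word w in the generators of Q, put

G = Q ∗ ⟨x⟩ ∗ G₀ and g = [w,x]a₀.

Projecting to G₀ shows that g has infinite order. So z ≠ 1 for every w.

If w dies in every finite quotient of Q, then g dies in every finite quotient of G.

Suppose instead that w survives in a finite quotient Q̄. Then g maps to a nontrivial element of the kernel of Q̄ ∗ ⟨x⟩ → Q̄. This kernel is free and of finite index. Free groups are residually finite 2-groups, so, after passing to a normal core, g has even order in a finite quotient of G.

Let Ω = W/[W,W]. By Lemma 4.4 and Proposition 4.3, the decorated sets **Y**(Ω,∅) and **Y**(Ω,Ω) always have a common cover. They have a common finite cover exactly when w survives in a finite quotient of Q.

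The number of generators of the presentation is independent of w. So W and a generating set of H can be fixed once and for all, and the two decorated sets are computable from w. Theorem 3.2 completes the proof. ∎

### 4.5. Proof of Theorem B

Here we fix the presentation and vary Ω and Σ. The starting point is a recursively presented group whose finite quotients cannot be recognized, a phenomenon studied in [Ra].

**The presentation.** In the free group Φ = ⟨a,b⟩, put

wⱼ = [b, a^{3^j} b a^{−3^j}] for j ≥ 0.

Let Pᵢ be the symmetric group on ℤ/3^{i+1}. Define fᵢ: Φ → Pᵢ by sending a to translation by 1 and b to the transposition of 0 and 3ⁱ.

The conjugate of b occurring in wⱼ maps to the transposition of 3ʲ and 3ʲ+3ⁱ. Its support is disjoint from that of fᵢ(b) if j < i, equal to it if j > i, and meets it in exactly one point if j = i. Hence

fᵢ(wⱼ) ≠ 1 if and only if i = j. (∗)

Let S ⊂ ℕ be recursively enumerable but not recursive. Let J be the normal closure in Φ of {wⱼ : j ∈ S}.

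Higman's embedding theorem [Hi2] says that every finitely generated, recursively presented group embeds in a finitely presented group. So there are a finitely presented group G₁ and elements ā, b̄ ∈ G₁ such that the map Φ → G₁ given by a ↦ ā, b ↦ b̄ has kernel J.

In G₁ × Φ, let Φ′ = ⟨āa, b̄b⟩ be the graph of this map. Then Φ ∩ Φ′ = J. We use the finite presentation

⟨G₁ × Φ, c, t | [c,a], [c,b], [t,āa], [t,b̄b], ρ = [c,t]⟩.

Extend fᵢ to F by killing every generator other than a and b, and let Fᵢ be its kernel. Compute a finite regular set Ωᵢ = W/Wᵢ with φ(Wᵢ) ⊂ Fᵢ × U. Let Σᵢ be the image of φ⁻¹(Fᵢ × U) in Ωᵢ.

**Claim.** *For the marking φ⁻¹(Fᵢ × U) ⊂ W, some component of Θ × W is twisted if and only if i ∈ S.*

A petal path whose first coordinate starts outside F crosses no marked edge. So, by Lemma 4.1, a twisted component exists exactly when some product of value 1 has an odd number of ρ-factors with conjugator in Fᵢ.

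*Suppose i ∈ S.* Modulo the relators other than ρ, the element wᵢ ∈ Φ ∩ Φ′ commutes with c and t, and hence with ρ. This gives a product of value 1 with exactly two ρ-factors, whose conjugators are 1 and wᵢ. By (∗), exactly one of these lies in Fᵢ.

*Suppose i ∉ S.* Then fᵢ(J) = 1 by (∗). Let

G₂ = ⟨G₁ × Φ, c | [c,a], [c,b]⟩.

By Britton's lemma, the subgroup ⟨Φ′,c⟩ of G₂ is the HNN extension of Φ′ in which c centralizes J.

Let G₂ act through fᵢ on the group algebra V = 𝔽₂[Pᵢ], and let δ ∈ V be the basis vector of the identity. Both c and J act trivially on V. Hence fixing V and Φ′ pointwise and sending c to cδ defines an automorphism, of order two, of V ⋊ ⟨Φ′,c⟩.

Form the HNN extension of V ⋊ G₂ along this automorphism, with stable letter t. The group V embeds in it. The natural map from F kills all relators other than ρ, and sends uρu⁻¹ to the basis vector of fᵢ(u).

In a product of value 1, these basis vectors sum to zero. The coefficient of δ shows that the number of ρ-factors with conjugator in Fᵢ is even. This proves the claim.

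**Conclusion.** Put 𝐘 = **Y**(W/[W,W],∅) and 𝐘ᵢ = **Y**(Ωᵢ,Σᵢ). If i ∉ S, the claim shows that 𝐘 and 𝐘ᵢ have a common cover.

Now let i ∈ S. Every W-map W → Ωᵢ is a left translation followed by the quotient map. So every pullback of 𝐘ᵢ to W has a twisted component.

Each fibre of Θ × W over W meets the same finite number k of components. In the pullback **Y**(W,∅) of 𝐘, every fibre meets 2k components. In a pullback of 𝐘ᵢ, some fibre meets fewer than 2k. So 𝐘 and 𝐘ᵢ have no common cover.

All these decorated sets satisfy one size bound, because Θ is fixed. By Theorem 3.2, π₁Z(𝐘ᵢ) is quasi-isometric to π₁Z(𝐘) exactly when i ∉ S. The complement of S is not recursively enumerable. ∎

## 5. From decorated sets to chamber systems

The proof of Theorem 3.2 has two steps, both in the language of Tits's chamber systems [Ti]. This section converts the graph Y into labels on a chamber system.

### 5.1. Systems

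Let K be a finite bipartite graph. A *K-system* is a nonempty set C with an equivalence relation ∼_v for each vertex v of K, subject to the grid condition below. The classes of ∼_v are the *v-panels*. The classes of the relation generated by ∼_v and ∼_w are the *{v,w}-residues*.

**Grid condition.** If v and w are adjacent, then within each {v,w}-residue, every v-panel meets every w-panel in exactly one element.

Such a residue is a *grid*, with the two kinds of panels as its rows and columns. In particular, all its v-panels have the same size. The condition holds automatically for a residue in which all panels of one of the two types are singletons.

A system is *connected* if its relations generate a single equivalence class. A *labelled* system also has a map μ from C to a finite set M.

A *covering* of labelled systems is a label-preserving map that takes each v-panel bijectively onto a v-panel. It then takes each grid bijectively onto a grid, preserving rows and columns. A covering of a connected system is surjective.

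### 5.2. The graph K

Let q = pᵐ with m ≥ 3, and let Π be the incidence graph of the projective plane over 𝔽_q. Call a point or line *rational* if it is defined over 𝔽ₚ. The graph L is an induced subgraph of Π with rational vertices.

Choose a point O whose homogeneous coordinates are linearly independent over 𝔽ₚ. It lies on no rational line. Since q+1 > p²+p+1, some line ℓ through O contains no rational point.

For a ∈ A, let a\* be the line through a and O. For b ∈ B, let b\* be the point b ∩ ℓ. Let K be the subgraph of Π induced on L and the *new* vertices O, ℓ and v\* (v ∈ L).

The only rational point of a\* is a, and the only rational line through b\* is b. Also a\* ∩ ℓ = O ≠ b\*. So the new vertices are distinct and lie outside L, and the edges of K outside L are exactly

v—v\* (v ∈ L), a\*—O (a ∈ A), b\*—ℓ (b ∈ B), O—ℓ.

In particular, the abstract graph K does not depend on m.

### 5.3. The system of a decorated set

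Let (Ω,Y) be a decorated set. For ω ∈ Ω and each new vertex u, define a set I_u(ω) as follows.

- I_O(ω) and I_ℓ(ω) are both the set of vertices of Y over ω.
- I_{v\*}(ω) is the set of v-edges of Y with an endpoint over ω.

Note that I_{v\*}(ω) = I_{v\*}(ωv).

For adjacent new vertices u and u′, call an element of I_u(ω) and an element of I_{u′}(ω) *incident* if they are equal vertices of Y, or if one is an endpoint of the other.

The elements of C(Ω,Y) are the pairs (ω,σ), where σ is a function with σ(u) ∈ I_u(ω). The domain of σ must be empty, a single new vertex, or two adjacent new vertices. The panels are defined as follows.

- For new u, put (ω,σ) ∼_u (ω′,σ′) if ω = ω′ and σ, σ′ become equal after u is deleted from their domains.
- For v ∈ L, the v-panel of (ω,σ) is {(ω,σ),(ωv,σ)} if dom σ ⊂ {v\*}. Otherwise it is a singleton.

The label of (ω,σ) records dom σ. If this domain has two elements, the label also records whether the two values of σ are incident. The label set M depends only on K.

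We check the grid condition for the three kinds of edges of K.

*Two new vertices u, u′.* The restriction of σ to the complement of {u,u′} is constant on a residue. If this restriction is empty, the residue is the grid

(I_u(ω) ⊔ {∗}) × (I_{u′}(ω) ⊔ {∗}),

where ∗ means "undefined". Otherwise, since K has no triangles, one of u and u′ can never lie in the domain. The panels of that type are then singletons.

*The vertices v and v\*.* If dom σ ⊂ {v\*}, the residue is the grid {ω,ωv} × (I_{v\*}(ω) ⊔ {∗}). Otherwise all its v-panels are singletons.

*Two vertices of L.* Here σ is constant on a residue. If σ is empty, the residue is a 2 × 2 grid, by admissibility. Otherwise the panels of at least one of the two types are singletons.

So C(Ω,Y) is a labelled K-system. It is connected because Ω is transitive. If (Ω,Y) has size at most β, its panels have at most β+1 elements.

**Proposition 5.1.** *Two decorated sets have a common cover if and only if their labelled systems have a common cover. For finite decorated sets, the same holds for common finite covers.*

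*Proof.* By construction, a pullback of decorated sets induces a covering of their systems. This proves one direction.

Conversely, let fᵢ: Ĉ → C(Ωᵢ,Yᵢ), for i = 1, 2, be coverings. Consider the elements of Ĉ whose label records the empty domain. They exist because fᵢ is surjective.

For v ∈ L, the v-panel of such an element ω consists of ω and one other such element, which we call ωv. The grid condition makes adjacent generators commute, so this defines an action of W. Let Ω′ be one orbit. The fᵢ restrict to W-maps Ω′ → Ωᵢ.

For ω ∈ Ω′ and new u, the map fᵢ identifies the u-panel of ω, with ω removed, with I_u(fᵢω). Comparing the two identifications gives bijections

ψ_{u,ω}: I_u(f₁ω) → I_u(f₂ω).

Both coverings preserve rows and columns in the {v,v\*}-residue of ω. Hence ψ_{v\*,ω} = ψ_{v\*,ωv}.

For adjacent new u and u′, both coverings preserve rows, columns and labels in the {u,u′}-residue of ω. So ψ_{u,ω} and ψ_{u′,ω} preserve incidence. In particular, ψ_{O,ω} = ψ_{ℓ,ω}.

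The maps ψ_{O,ω} on vertices and ψ_{v\*,ω} on edges thus form an isomorphism f₁\*Y₁ → f₂\*Y₂ over Ω′. If Ĉ is finite, so is Ω′. ∎

## 6. From chamber systems to buildings

We now make all panels the same size, and record the labels in the relative position of neighbouring projective planes.

### 6.1. Permutations that record labels

Let ℙ be the projective line over 𝔽_q, where q = pᵐ.

**Lemma 6.1.** *Let I be a finite set. For all sufficiently large m there are permutations αᵢ of ℙ, for i ∈ I, with the following property. Suppose i, i′, j, j′ ∈ I with i ≠ i′, and γ, γ′ ∈ PΓL₂(q) satisfy*

γ′ α_{i′} αᵢ⁻¹ = α_{j′} αⱼ⁻¹ γ.

*Then γ = γ′ = 1, j = i and j′ = i′.*

*Proof.* An element of PΓL₂(q) that fixes three points is conjugate to a field automorphism. So a nontrivial element fixes at most √q+1 points.

Fix s ≥ 7. An s-element set invariant under a given nontrivial element is determined by its fixed points, say k of them, together with one point from each of its at most (s−k)/2 other cycles. So there are O(q^{s/2}) such sets.

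Since |PΓL₂(q)| ≤ mq³, the number of s-element sets with nontrivial setwise stabilizer is

O(mq^{3+s/2}) = o(qˢ).

Fix distinct integers sᵢ ≥ 7 for i ∈ I. Independently chosen random subsets Λᵢ ⊂ ℙ of sizes sᵢ are pairwise disjoint and have trivial stabilizers, with probability tending to 1 as m → ∞. Choose such sets, and let αᵢ be a cycle with support Λᵢ.

Suppose the displayed equation holds. Then γ and γ′ agree outside a set of at most 4 max sᵢ points. For large m, the bound on fixed points gives γ = γ′.

So γ conjugates α_{i′}αᵢ⁻¹ to α_{j′}αⱼ⁻¹. Comparing cycle lengths gives {j,j′} = {i,i′} and γΛᵢ = Λᵢ. Hence γ = 1. Finally, αᵢ ≠ αᵢ⁻¹, so j = i and j′ = i′. ∎

Put N = (β+1)!, which is divisible by every panel size that occurs. Put

I = {1,2} × M × (ℤ/N)².

Neither I nor the graph K depends on m. We can therefore choose m so large that Lemma 6.1 applies and the following conditions hold.

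- There are distinct points o₁, o₂ outside K that lie on no line of K.
- Some line outside K contains neither o₁ nor o₂.

Suitable m, o₁, o₂ and αᵢ can be found by exhaustive search. They depend only on W and β.

For each vertex v of Π, fix a projective identification of its set of neighbours with ℙ. By the fundamental theorem of projective geometry, a graph automorphism of Π taking v to v′ induces an element of PΓL₂(q) in these coordinates. This includes the automorphisms that exchange points and lines.

### 6.2. Making the panels uniform

Let C be a connected labelled K-system, possibly infinite, whose panel sizes divide N. For v ∉ K, declare all v-panels to be singletons. Since K is an induced subgraph of Π, this makes C a Π-system. Write k_v(c) for the size of the v-panel of c.

For a vertex v of Π, define κ(v) to be

- 1 if v is a point;
- 2 if v is a line containing neither o₁ nor o₂;
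- 3 if v is a line containing o₁ or o₂.

Every vertex of K has κ equal to 1 or 2.

Let D = C × (ℤ/N)³. Put (c,x) ∼_v (c′,x′) if c ∼_v c′ and x′−x is a multiple of k_v(c) times the κ(v)-th basis vector. Each panel of D has k_v(c)·N/k_v(c) = N elements.

For adjacent v and w we have κ(v) ≠ κ(w), and k_v and k_w are constant on each {v,w}-residue of C. So each {v,w}-residue of D is a product of two grids, and is an N × N grid.

The system D is connected. The types in K move c freely while x stays fixed, and the types outside K move all three coordinates of x freely.

Define

λ(c,x) = (μ(c), x₁, x₂).

For s = 1, 2, this function has two properties.

**(a)** It is injective on each o_s-panel, since such a panel varies exactly x₁.

**(b)** It is constant on each w-panel for a line w through o_s, since such a panel varies only x₃.

For d ∈ D, put α_{o_s,d} = α_{(s,λ(d))}. For every other vertex v of Π, put α_{v,d} = 1.

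### 6.3. The complex

Take one copy of R for each triple (d,v,w), where d ∈ D, v is a point and w is a line through v. Identify side k of (d,v,w) with side k of (d′,v′,w′) under the following conditions.

| Side | Condition |
|---|---|
| 1 | d = d′ and v = v′ |
| 2 | d = d′ and w = w′ |
| 3 | v = v′, w = w′ and d ∼_w d′ |
| 4 | v = v′, d ∼_v d′ and α_{v,d}⁻¹(w) = α_{v,d′}⁻¹(w′) |

In the last row, the lines through v are regarded as elements of ℙ. Each row defines an equivalence relation. Call the resulting complex Z(C).

Its vertices correspond to the residues for pairs of consecutive sides. The link at a vertex has a vertex for each panel of the residue and an edge for each triple in it. We compute these links.

- **Type {1,2}.** Here d is fixed and (v,w) ranges over all flags. The link is Π.
- **Type {2,3}.** Here w is fixed, d ranges over a w-panel, and v ranges over the points of w. The link is K_{N,q+1}.
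- **Type {4,1}.** Here v is fixed. The element d ranges over a v-panel and α_{v,d}⁻¹(w) ranges over ℙ. Each of the two relations changes exactly one of these coordinates. The link is K_{N,q+1}.
- **Type {3,4}.** Here v is fixed. If v ∉ {o₁,o₂}, then w is fixed too, and d ranges over an N × N grid of D. If v = o_s, write d = (c,x). By (b), the data c, x₂ and α_{v,d}⁻¹(w) are fixed. Relation 4 varies x₁ freely, relation 3 varies x₃ freely, and these two coordinates determine the triple. In both cases the link is K_{N,N}.

We call the vertices of type {1,2} *centres*, and identify them with the elements of D. The edges at a centre d are its *spokes* (d,v), one for each vertex v of Π. The spokes (d,v) and (d′,v′) have the same outer endpoint exactly when v = v′ and d ∼_v d′.

Since D is connected, so is Z(C). Thus Z(C) is a building complex whenever C is finite.

Two spokes with the same outer endpoint determine a bijection between the faces containing the first and the faces containing the second. Two faces correspond when they share their other edge at that endpoint. We call this bijection the *transition*. Coverings preserve transitions.

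The faces containing (d,v) are indexed by the neighbours of v, hence by ℙ. By rows 3 and 4 of the table, the transition from (d,v) to (d′,v) is

α_{v,d′} α_{v,d}⁻¹. (∗∗)

### 6.4. Recovering the system

**Proposition 6.2.** *Let C₁ and C₂ be connected labelled K-systems whose panel sizes divide N. They have a common cover if and only if Z(C₁) and Z(C₂) do. If C₁ and C₂ are finite, the same holds for common finite covers.*

*Proof.* A common cover of the systems may be assumed connected. A covering C′ → C of connected systems induces a covering D′ → D that preserves λ. This induces a map Z(C′) → Z(C). By the description of the links, this map is an isomorphism on every link, so it is a covering. This proves one direction.

Conversely, let fᵢ: Ẑ → Z(Cᵢ), for i = 1, 2, be coverings. The centres are exactly the vertices whose links are not complete bipartite. So both coverings determine the same set D̂ of centres in Ẑ, and they restrict to maps fᵢ: D̂ → Dᵢ.

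At e ∈ D̂, each covering identifies the link with Π. Let g_e ∈ Aut(Π) convert the f₁-coordinates to the f₂-coordinates.

**Step 1: g_e = 1 and λ(f₁e) = λ(f₂e) for every e ∈ D̂.**

Fix s ∈ {1,2}. Consider the spoke at e whose f₁-type is o_s. Take a different spoke with the same outer endpoint, and let e′ be its centre. By (a), the indices

i = (s, λ(f₁e)) and i′ = (s, λ(f₁e′))

are distinct.

Both spokes have f₂-type v = g_e(o_s) = g_{e′}(o_s). Let γ, γ′ ∈ PΓL₂(q) be the maps from the neighbours of o_s to the neighbours of v induced by g_e and g_{e′}. Computing the transition between the two spokes in both coordinate systems, (∗∗) gives

γ′ α_{i′} αᵢ⁻¹ = α_{v,f₂e′} α_{v,f₂e}⁻¹ γ.

If v were neither o₁ nor o₂, the right side would equal γ. This would contradict Lemma 6.1 applied with j = j′. So v is o₁ or o₂, and Lemma 6.1 gives

v = o_s, λ(f₂e) = λ(f₁e), γ = 1.

Thus g_e is a collineation that fixes every line through o₁ and every line through o₂. Each point off the line o₁o₂ is the intersection of two such lines, so it is fixed. Every line other than o₁o₂ contains at least two of these fixed points. Hence g_e = 1.

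**Step 2: a common cover of the systems.**

By Step 1, every spoke of Ẑ has a well-defined type, and every centre has a well-defined value λ = (μ,x₁,x₂).

For v ∈ K, put e ∼_v e′ if the spokes of type v at e and e′ have the same outer endpoint. Each fᵢ maps these panels bijectively onto v-panels of Dᵢ.

Let v and w be adjacent in K. The face at e between the spokes of types v and w has a vertex opposite to e. Since o₁, o₂ ∉ K, the centres of the N² faces at that vertex map bijectively onto a {v,w}-residue of Dᵢ. These centres form a grid in D̂, whose rows and columns have N elements and are therefore whole panels. So they form the {v,w}-residue of e, and D̂ is a K-system.

Let Ĉ ⊂ D̂ be the nonempty subset on which x₁ = x₂ = 0. Give it the restricted relations and the label μ.

In Dᵢ, the types in K change only c, x₁ and x₂. So for (c,x) with x₁ = x₂ = 0, the part of its panel or grid on which x₁ = x₂ = 0 projects bijectively onto the corresponding panel or grid of c in Cᵢ.

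It follows that Ĉ is a labelled K-system and that both maps Ĉ → Dᵢ → Cᵢ are coverings. If Ẑ is finite, so is Ĉ. ∎

**Proof of Theorem 3.2.** Put Z(𝐘) = Z(C(𝐘)), with the choices of §6.1. For finite 𝐘 this is a building complex, and every step of its construction is effective. Two connected complexes have a common cover exactly when their universal covers are isomorphic. Both assertions now follow from Propositions 5.1 and 6.2. ∎

This completes the proofs of Theorems A, B and C.

The building in Theorem C varies with i. We leave open whether commensurability is undecidable among the uniform lattices of a single Fuchsian building.
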